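\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1:} {\em #2}\par\nopagebreak}
\numberwithin{equation}{section}

\title{On surfaces with $p_g$ close to $q^2/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a minimal complex surface of general type with $q\ge 3$ and with $\chi<\frac{193}{750}(q-2)^2$ or $K^2<\frac{56}{25}(q-2)^2$ is either a product of two curves or is fibred over a curve of genus $>\frac58(q-2)+1$. Thus the products of two curves of equal genus, which have $p_g=q^2/4$, are separated by a gap of order $q^2$ from all other surfaces with no pencil of genus $>q/2$.
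We also determine, up to error terms, the triples $(q,\chi,K^2)$ with $q\ge3$ and $K^2\le 8\chi$ that occur for surfaces with no pencil of genus $\ge2$.
\end{abstract}
\maketitle

\section{Introduction}
A surface with many $1$-forms and few $2$-forms is expected to be built out of curves. The classical result of this kind is due to Castelnuovo and de Franchis: a surface with no irrational pencil of genus $\ge2$ satisfies $p_g\ge 2q-3$.

The surfaces on the line $p_g=2q-3$ were studied by Barja, Naranjo and Pirola (\cite{bnp}) and by Mendes Lopes and Pardini (\cite{mp}), who asked whether they can lack such a pencil when $q\ge4$. This happens for $q=4$ (Schoen, \cite{schoen}), but neither for $q=5$ (\cite{mpp}) nor for $q\ge6$ (Du and Ling, \cite{dl}). Related lower bounds for Hodge numbers are given in \cite{cp} and \cite{lp}. All these bounds are linear in $q$, whereas the basic examples grow quadratically. The product of two curves of genus $q/2$ has
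$$\chi=\tfrac14(q-2)^2,\qquad K^2=2(q-2)^2,$$
and the symmetric square of a curve of genus $q\ge 3$, which has no pencil of genus $\ge2$, has
$$\chi=\tfrac12(q-1)(q-2),\qquad K^2=(q-1)(4q-9).$$

Our main result is a structure theorem in a quadratic range that extends strictly beyond the invariants of the products:
\begin{thm}\label{gap}
Let $S$ be a minimal complex surface of general type with irregularity $q\ge3$. Assume that
$$\chi(S)<\frac{193}{750}(q-2)^2\qquad\text{or}\qquad K_S^2<\frac{56}{25}(q-2)^2.$$
Then one of the following holds:
\begin{enumerate}
\item $S$ is the product of two curves;
\item $S$ has an irrational pencil of genus $b>\frac58(q-2)+1$.
\end{enumerate}
\end{thm}
What matters about the constants is that $\frac{193}{750}>\frac14$ and $\frac{56}{25}>2$. Among the surfaces with no pencil of genus $>q/2$, the products are therefore not only extremal but isolated: every other such surface has $\chi$ and $K^2$ larger by a fixed proportion. An alternative like (2) is needed, as the genus 2 fibrations of \cite[Thm.~1.1]{mp} show. Taking $\chi=q-2\ge4$ one recovers the theorem of Du and Ling.

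Next we consider the problem with which \cite{mp} opens, that of the place of irregular surfaces in the geography. For $q\ge3$ let $\Sc_q$ be the class of minimal surfaces of general type with irregularity $q$ and no irrational pencil of genus $\ge2$. These satisfy the Severi inequality $K^2\ge4\chi$ (\cite{severi}), which is refined in \cite{lz}, \cite{conti} and \cite{dll} by terms linear in $q$. For $\Sc_q$ the correct term has order $q\sqrt\chi$:
\begin{thm}\label{geo}
There is an absolute constant $c$ such that for every $q\ge3$:
\begin{enumerate}
\item every surface in $\Sc_q$ satisfies $K^2\ge4\chi+\frac15(q-2)\sqrt{\chi}$;
\item every pair of positive integers $(\chi,K^2)$ with
$$4\chi+c\,q\sqrt\chi\le K^2\le 8\chi-c\,(q^2+\sqrt\chi)$$
is realized by a surface in $\Sc_q$.
\end{enumerate}
\end{thm}

For fixed $q$ the lower boundary is governed by a single number:
\begin{thm}\label{boundary}
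Let $q\ge3$ and let $v_q$ be the least value of $K^2$ on $\Sc_q$. Then:
\begin{enumerate}
\item every surface in $\Sc_q$ satisfies $K^2\ge4\chi+\sqrt{8v_q\chi}-8v_q$;
\item there is a constant $c_q$ such that every pair of positive integers $(\chi,K^2)$ with
$$4\chi+\sqrt{8v_q\chi}+c_q\chi^{1/4}\le K^2\le8\chi-c_q\sqrt\chi$$
is realized by a surface in $\Sc_q$.
\end{enumerate}
\end{thm}
By \cite[Thm.~1.1]{dll} and \cite{schoen} one has $v_3=6$ and $v_4=16$. In general, Theorem \ref{gap} gives $\frac{56}{25}(q-2)^2\le v_q\le(q-1)(4q-9)$. We do not obtain the optimal constants, and the following remains open:

\smallskip
{\bf Question.} {\em Do the surfaces in $\Sc_q$ satisfy $\chi\ge(\frac12-o(1))q^2$ and $K^2\ge(4-o(1))q^2$ as $q\to\infty$?}
\smallskip

To prove Theorem \ref{gap} we bound $K^2$ and $h^{1,1}$ by unrelated methods, and add the results in Noether's formula. For $K^2$ we show that $q-2$ is at most the expected order of vanishing of the canonical class at a very general point. This invariant is familiar from Diophantine approximation (cf.\ \cite{mr}), and twisting by the Poincar\'e class on a product is a device of Mumford and Vojta. The gap then comes from the gap in Seshadri constants at very general points, which rests on \cite{el} and its refinement in \cite{kss}, \cite{bas}. For $h^{1,1}$ we apply the Hodge index theorem to products of $1$-forms, as is done for another purpose in \cite[\S3.5]{brr}, after a normalization in the style of Kempf and Ness. The examples are constructed by the methods of Persson (\cite{persson}) and Catanese (\cite{cat}).

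\subsection{Notation and assumptions}
We work over the complex numbers. The letter $S$ stands for a minimal surface of general type with irregularity $q\ge3$. We set
$$n:=q-2,\qquad V:=H^0(\Omega^1_S),\qquad \De(S):=K_S^2-4\chi(S).$$
A fibration is a surjective morphism with connected fibres onto a smooth curve. It is an irrational pencil of genus $b$ if the base has genus $b>0$. By the Castelnuovo--de Franchis Theorem, a subspace of $V$ of dimension $\ge2$ on which the wedge product vanishes is pulled back from the base of an irrational pencil. In particular, a surface in $\Sc_q$ has generically finite Albanese map, and so it contains only finitely many rational curves.

\section{Proof of Theorem \ref{gap}}
In this section we assume that $S$ is not a product and that the base genus $b$ of every fibration of $S$ satisfies $b-1\le\frac58n$. We have to prove that $K_S^2\ge\frac{56}{25}n^2$ and $\chi(S)\ge\frac{193}{750}n^2$.

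Let $L$ be an ample $\Q$-divisor and let $\pi$ be the blow-up of $S$ at a very general point, with exceptional curve $E$. We denote by $\ep(L)$ the Seshadri constant of $L$ at that point and by $\mu(L)>0$ the maximal $L$-slope of a subsheaf of $\Omega^1_S$, and we set
$$\si(L):=\frac1{L^2}\int_0^\infty\vol(\pi^*L-uE)\,du.$$
These three functions are homogeneous of degree 1 in $L$.

\begin{proof}
\step{1}{If $S$ has a fibration with $b-1\ge\frac38n$, then $K_S^2\ge\frac94n^2$ and $\chi(S)\ge\frac9{32}n^2$.}
Let $g$ be the fibre genus of any fibration of $S$. Since $S$ is not a product, one has $q-b\le(5g+1)/6$ by Xiao's bound \cite{xiao}. (If the fibration is locally trivial, the Hurwitz formula already gives $q-b\le(g+1)/2$.) Equivalently:
\begin{equation}\label{xiao}
g-1\ge\tfrac65\big(n-(b-1)\big).
\end{equation}
For $\frac38n\le b-1\le\frac58n$ this gives $(g-1)(b-1)\ge\frac65\cdot\frac{15}{64}n^2=\frac9{32}n^2$. Now apply the inequalities $\chi(S)\ge(g-1)(b-1)$ and $K_S^2\ge8(g-1)(b-1)$ of \cite{appendix}.

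\step{2}{For every ample $\Q$-divisor $L$ one has $nL^2\le2\si(L)\mu(L)$.}
We may assume that $L$ is integral. Choose a basis $\om_1,\dots,\om_q$ of $V$ with $L\cdot[i\om_j\wedge\bar\om_k]=\delta_{jk}$. The class $\theta:=\sum_j[i\om_j\wedge\bar\om_j]$ satisfies $\theta L=q$. On $S\times S$, with projections $p_1,p_2$, consider the class
$$P:=-\sum_j\big[\,i\,p_1^*\om_j\wedge p_2^*\bar\om_j+i\,p_2^*\om_j\wedge p_1^*\bar\om_j\,\big].$$
Up to sign, this is the tensor inverse to the skew form $(\alpha,\beta)\mapsto\alpha\beta L$ on $H^1(S,\Q)$. So $P$ is rational of type $(1,1)$, and we may regard it as a $\Q$-divisor.

Let $C\in|kL|$ be very general, with $k$ large and divisible. By the Mehta--Ramanathan theorem the maximal slope of $\Omega^1_S|_C$ is $k\mu(L)$. Hence that of its $j$-th symmetric power is $jk\mu(L)$. Let $\Gamma\subset C\times S$ be the graph of the inclusion, and on $C\times S$ set
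$$M:=p_2^*L+tP,\qquad t:=L^2/2.$$
On this threefold $P^3=P(p_2^*L)^2=0$ by the K\"unneth decomposition, while $P^2p_2^*L=P\Gamma=-2\theta C=-2kq$. Therefore:
\begin{equation}\label{numbers}
M^3=-\tfrac32kq(L^2)^2,\qquad M\Gamma=k(1-q)L^2.
\end{equation}

The restriction $M_x$ of $M$ to $\{x\}\times S$ is numerically equivalent to $L$. So for $m$ large and divisible $\OO(mM)$ has no higher direct images on $C$, and by Riemann--Roch the bundle $\Fc:=p_{1*}\OO(mM)$ satisfies
$$\rk\Fc=\tfrac12m^2L^2+O(m),\qquad\deg\Fc=\tfrac16m^3M^3+O(m^2).$$
The subsheaves $\Fc^j:=p_{1*}(\OO(mM)\otimes\mathcal I_\Gamma^j)$ form a finite filtration of $\Fc$. The conormal bundle of $\Gamma$ is $\Omega^1_S|_C$, so $\Fc^j/\Fc^{j+1}$ embeds in $\mathrm{Sym}^j(\Omega^1_S|_C)\otimes\OO_\Gamma(mM)$. Adding the resulting bounds on the degrees, we get:
\begin{equation}\label{degree}
\deg\Fc\le k\mu(L)\sum_{j\ge1}\rk\Fc^j+m\,(M\Gamma)\rk\Fc.
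\end{equation}
Fix $x\in C$ which is a very general point of $S$. By semicontinuity $\rk\Fc^j\le h^0(\OO(mM_x)\otimes\mathfrak m_x^j)$. Since the volume depends only on the numerical class, it follows that
$$\sum_{j\ge1}\rk\Fc^j\le\tfrac12m^3L^2\si(L)+o(m^3).$$
Divide \eqref{degree} by $\frac12km^3L^2$ and let $m\to\infty$. By \eqref{numbers} the result is $-\frac12qL^2\le\si(L)\mu(L)+(1-q)L^2$, which is the claim.

\step{3}{One has $3\si(L)\le\ep+L^2/\ep$, where $\ep=\ep(L)$.}
By \cite[\S4.3, \S6.2]{lm} we can write $\vol(\pi^*L-uE)=2\int_u^\infty w$, where $w(u)$ is the length of a slice of an Okounkov body. Thus $w\ge0$ is concave on an interval $[0,u_0]$ and vanishes afterwards. Moreover $\int w=L^2/2$, and $w(u)=u$ on $[0,\ep]$, where the volume equals $L^2-u^2$. By concavity $\ep u_0\le L^2$.

Let $w_0$ be the function whose graph bounds the triangle with vertices $(0,0)$, $(\ep,\ep)$, $(L^2/\ep,0)$, extended by zero. The difference $w-w_0$ has integral $0$, vanishes on $[0,\ep]$, is concave on $[\ep,u_0]$ and is $\le0$ after $u_0$. So there is $u_1$ such that $(u-u_1)(w-w_0)\le0$ everywhere. Hence
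$$\si(L)=\frac2{L^2}\int uw\le\frac2{L^2}\int uw_0=\frac13\Big(\ep+\frac{L^2}\ep\Big).$$

\step{4}{If $\ep(L)^2<\frac78L^2$, then $\ep(L)=LF$, where $F$ is the fibre of a fibration.}
Since $\ep(L)^2<L^2$, through a very general point $x$ there is an irreducible curve $D$, of multiplicity $m$ at $x$, with $LD=m\ep(L)$. These curves move with $x$ in an algebraic family, and the index theorem gives $D^2<\frac78m^2$.

If $m\ge2$ the family has dimension $2$, and by \cite[Thm.~A]{kss} (see also \cite{bas}) the number $D^2-m(m-1)$ is at least the gonality of the normalization of $D$. As $S$ is not uniruled, we get $D^2\ge m^2-m+2\ge\frac78m^2$, a contradiction. So $m=1$ and $D^2=0$, and the curves $D$ are the fibres of a fibration.

\step{5}{One has $K_S^2\ge\frac{56}{25}n^2$.}
Assume the contrary. Take $L=K_S+\delta A$, with $A$ ample and $\delta>0$ a small rational number. The sheaf $\Omega^1_S$ is semistable with respect to $K_S$ (\cite{enoki}), so $\mu(L)\le\frac12K_S^2+\delta\mu(A)$. By Steps 2 and 3:
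\begin{equation}\label{sesh}
3n\le\big(1+O(\delta)\big)\Big(\ep(L)+\frac{L^2}{\ep(L)}\Big).
\end{equation}
The function $\ep+L^2/\ep$ is decreasing for $0<\ep\le\sqrt{L^2}$. If $\ep(L)^2\ge\frac78L^2$, then \eqref{sesh} gives $9n^2\le\frac{225}{56}K_S^2+O(\delta)$, which is false for small $\delta$.

So by Step 4 there is a fibration whose fibre genus $g$ satisfies $2g-2\le LF=\ep(L)\le\sqrt{L^2}$. Let $\delta\to0$ along a sequence for which $e:=2g-2$ is constant. We obtain $e\le\sqrt{K_S^2}<\frac32n$ and, from \eqref{sesh},
$$e(3n-e)\le K_S^2<\tfrac75n\cdot\tfrac85n.$$
Hence $e<\frac75n$, and \eqref{xiao} gives $b-1>\frac5{12}n$. Then $K_S^2\ge\frac94n^2$ by Step 1, a contradiction.

\medskip
It remains to bound $\chi(S)$. Since $\frac9{32}>\frac{193}{750}$, by Step 1 we may assume from now on that every fibration has $b<q/2$.

By the Hodge index theorem the intersection form on $H^{1,1}(S,\R)$ is Lorentzian. Let $\mathcal C$ be the component of $\{H^2>0\}$ that contains the K\"ahler classes. For $0\ne\om\in V$ the class $T_\om:=[i\om\wedge\bar\om]$ is a nonzero isotropic vector in $\overline{\mathcal C}$, and
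$$T_\om T_\eta=\int_S\om\wedge\eta\wedge\bar\om\wedge\bar\eta=:\|\om\wedge\eta\|^2.$$
Hence the Hermitian form $h_H(\om,\eta):=H\cdot[i\om\wedge\bar\eta]$ on $V$ is positive definite for $H\in\mathcal C$ and semidefinite for $H\in\overline{\mathcal C}$.

\step{6}{There are $H\in\mathcal C$ with $H^2=q$ and an $h_H$-orthonormal basis $\om_1,\dots,\om_q$ of $V$ such that $H=\sum_jT_{\om_j}$.}
We claim that $\det h_H$ attains a minimum on $\{H\in\mathcal C\mid H^2=q\}$. Fix a point $H_0$ of this hyperboloid. Any other point can be written as $H=e^sN+e^{-s}N'$, where $s\ge0$ and $N,N'\in\overline{\mathcal C}$ are isotropic with $N+N'=H_0$. The pairs $(N,N')$ form a compact set. If $1\ge a_1\ge\dots\ge a_q\ge0$ are the eigenvalues of $h_N$ with respect to $h_{H_0}$, then
$$\det h_H/\det h_{H_0}=\prod_j\big(e^sa_j+e^{-s}(1-a_j)\big).$$
If $\om$ is in the kernel of $h_N$, then $T_\om$ is proportional to $N$. So the wedge product vanishes on this kernel, which therefore has dimension $<q/2$. Thus $a_r>0$ for $r:=\lfloor q/2\rfloor+1$, and by compactness $a_r\ge a$ for a constant $a>0$. The product is then at least $a^re^{(2r-q)s}$, which tends to infinity with $s$. This proves the claim.

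Let $H$ be a minimum point, choose an $h_H$-orthonormal basis and put $\theta=\sum_jT_{\om_j}$. The derivative of $\log\det h_H$ in the direction $\xi$ is $\theta\xi$, and it vanishes for $\xi\in H^\perp$. So $\theta$ is a multiple of $H$, and $\theta H=q=H^2$ gives $\theta=H$.

\step{7}{The numbers $R_{jk,lm}:=\int_S\om_j\wedge\om_k\wedge\bar\om_l\wedge\bar\om_m$ satisfy $\sum_{j<k,\,l<m}|R_{jk,lm}|^2\le1$.}
If $\om,\eta$ are orthonormal, then $(T_\om+T_\eta)H=2$, and the index theorem gives $2\|\om\wedge\eta\|^2=(T_\om+T_\eta)^2\le4/q$. Hence every decomposable tensor $\xi=\sum_{j<k}c_{jk}\,\om_j\wedge\om_k$ satisfies
\begin{equation}\label{dec}
\|\xi\|^2\le\frac2q\sum_{j<k}|c_{jk}|^2.
\end{equation}
In local coordinates write $\om_j\wedge\om_k=p_{jk}\,dz_1\wedge dz_2$ and $dv=dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2$. At each point $x$ the numbers $\overline{p_{jk}(x)}$ are the minors of a $2\times q$ matrix, so the tensor $\xi_x:=\sum_{j<k}\overline{p_{jk}(x)}\,\om_j\wedge\om_k$ is decomposable. The measure $\|\xi_x\|^2dv$ does not depend on the coordinates. Using $\overline{R_{jk,lm}}=\int\bar p_{jk}p_{lm}\,dv$ and \eqref{dec}, we obtain
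$$\sum_{j<k,\,l<m}|R_{jk,lm}|^2=\int_S\|\xi_x\|^2dv\le\frac2q\sum_{j<k}\|\om_j\wedge\om_k\|^2=\frac{H^2}q=1.$$

\step{8}{One has $h^{1,1}(S)\ge2q+\frac13n^2$ and $\chi(S)\ge\frac{193}{750}n^2$.}
Put $N_{jl}:=[i\om_j\wedge\bar\om_l]$ and let $B$ be the Hermitian $q^2\times q^2$ matrix with entries
$$B_{(j,l),(m,k)}:=N_{jl}\cdot\overline{N_{mk}}=R_{jk,lm}.$$
Its rank is at most $h^{1,1}(S)$. Its trace is $\sum_{j,l}R_{jl,lj}=-H^2=-q$, and by Step 7 the trace of $B^2$ is at most $4$. Since $\sum_mN_{jl}N_{mm}=N_{jl}H=\delta_{jl}$, one eigenvalue of $B$ is $1$. The others have sum $-(q+1)$, and the sum of their squares is at most $3$. By the Cauchy--Schwarz inequality,
$$h^{1,1}(S)\ge1+\tfrac13(q+1)^2=2q+\tfrac13n^2.$$
Finally $c_2(S)=2\chi(S)+h^{1,1}(S)-2q$, so Noether's formula and Step 5 give
$$10\chi(S)=K_S^2+h^{1,1}(S)-2q\ge\big(\tfrac{56}{25}+\tfrac13\big)n^2=\tfrac{193}{75}n^2.$$
This completes the proof.
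\end{proof}

\section{Proofs of Theorem \ref{geo} and Theorem \ref{boundary}}
The two theorems rest on the same inequality and on the same constructions, so we prove them together.

We denote by $Y_0\in\Sc_q$ the symmetric square of a hyperelliptic curve $C$ of genus $q$. It has a finite map of degree $4$ onto $(\pp^1)^{(2)}=\pp^2$, and the pull-back $H$ of a line satisfies $H^2=4$ and $K_{Y_0}H=4q-6$. The divisor $2qH-K_{Y_0}$ is nef. Indeed, its pull-back to $C\times C$ is numerically the sum of the diagonal and of $2q+2$ fibres of each projection, and this sum has positive degree on the diagonal.

\begin{proof}
\step{1}{Every $S\in\Sc_q$ satisfies $\chi(S)\le\phi(\De(S))$, where $\phi(x):=\frac{x^2}{8v_q}+2x$.}
We use induction on the degree of the Albanese map onto its image. If $K_S^2\ge\frac92\chi(S)$, then $\chi(S)\le2\De(S)$ and we are done. Otherwise the Albanese map factors through an involution, by \cite[Thm.~3.1]{lz} (see also \cite[\S6]{bps}). The minimal model $Y$ of the quotient has irregularity $q\ge3$ and no pencil of genus $\ge2$. Hence $Y\in\Sc_q$, and the claim holds for $Y$.

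The surface $S$ is birational to a flat double cover of $Y$ with reduced, possibly empty, branch divisor in $|2L|$. Set $\ell:=K_YL\ge0$. The formulae for the canonical resolution (\cite[V.22]{bhpv}) and the index theorem give
$$\De(S)\ge2\De(Y)+2\ell,\qquad\chi(S)\le2\chi(Y)+\frac{\ell+L^2}2\le2\phi(\De(Y))+\frac\ell2+\frac{\ell^2}{2v_q}.$$
Since $\De(Y)\ge0$, the last expression is at most $\phi(2\De(Y)+2\ell)\le\phi(\De(S))$.

\medskip
Step 1 gives $(\De+8v_q)^2\ge8v_q\chi$, which is Theorem \ref{boundary}\,(1). By Theorem \ref{gap} we have $v_q\ge2n^2$ and $n\le2\sqrt\chi$. So $\De<\frac15n\sqrt\chi$ would imply $\phi(\De)<\frac1{400}\chi+\frac45\chi<\chi$. This proves Theorem \ref{geo}\,(1), and we turn to the constructions.

\step{2}{Let $\pi\colon Y\to\pp^2$ be a finite map from a smooth surface and let $H$ be the pull-back of a line. Let $Z\subset\mathbb A^2$ be the scheme $f(u)=g(v)=0$, where $f,g$ have positive degrees $\le w$. If $N-(2w+3)H$ is nef, then the restriction of $H^0(K_Y+N)$ to $\pi^{-1}Z$ is surjective, and its kernel has no base points outside $\pi^{-1}Z$.}
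By Kodaira vanishing the sheaf $\pi_*\OO(K_Y+N-2wH)$ is $0$-regular, hence globally generated. It is now enough to observe that $H^0(\OO_{\pp^2}(2w))$ maps onto $H^0(\OO_Z)$ and that $\mathcal I_Z(2w)$ is globally generated.

\medskip
By Bertini's theorem we can thus prescribe jets of a curve in $|K_Y+N|$ at chosen points over the grid $Z$, while the curve avoids the other points of $\pi^{-1}Z$. Away from the chosen points it can be taken smooth, transversal to finitely many given smooth curves and disjoint from a given finite set. We always take general coordinates and general roots of $f$ and $g$. Then $\pi$ is \'etale over $Z$, and for $Y\in\Sc_q$ no rational curve meets $\pi^{-1}Z$.

\step{3}{Let $Y'$ be a smooth surface birational to a surface in $\Sc_q$, let $X\to Y'$ be a finite normal cover and let $\nu\colon S\to X$ be the minimal resolution. Assume that $K_X$ is $\Q$-Cartier and nef, that $h^1(\OO_X)=q$, that $H^0(\om_X)$ maps onto $\om_X/\nu_*\om_S$, and that $X$ has only canonical singularities over the rational curves of $Y'$. Then $S\in\Sc_q$.}
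We have $q(S)=h^1(\nu_*\om_S)=h^1(\om_X)=q$. So all $1$-forms come from $Y'$, and $S$ has no pencil of genus $\ge2$. A $(-1)$-curve of $S$ would map onto a rational curve of $Y'$, over which $K_S=\nu^*K_X$. This is impossible since $K_X$ is nef.

\medskip
From now on $(\chi,K^2)$ is the pair to be realized, and $\De:=K^2-4\chi$.

\step{4}{There are constants $\gamma,c>0$ such that the pair is realized in $\Sc_q$ if $\De\le\gamma\chi$ and
$$\text{\rm(a)}\ \ \De\ge c\,q\sqrt\chi\qquad\text{or}\qquad\text{\rm(b)}\ \ \De\ge\sqrt{8v_q\chi}+c\,\chi^{1/4}.$$
The constants are absolute in case {\rm(a)} and depend on $q$ in case {\rm(b)}.}
The implied constants below follow the same convention. In case (a) take $Y=Y_0$ and $M=H$. In case (b) take $Y\in\Sc_q$ with $K_Y^2=v_q$, any finite map to $\pp^2$, and $M=K_Y$. In both cases $M$ and $2qM-K_Y$ are nef, the numbers $M^2,MH,H^2$ are positive and $O(1)$, the numbers $K_YM,K_YH$ are $O(q)$, and $K_Y^2,\chi(Y)$ are $O(q^2)$. Taking $c\ge1\ge\gamma$, we also have $\De\ge q\sqrt\chi$, hence $q\le\sqrt\chi$ and $q^2\le\De$.

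Let $e:=\lceil c_1\sqrt\De\rceil$, with $c_1$ to be chosen, and set
$$L_m:=mM+eH,\qquad\chi_m:=2\chi(Y)+\tfrac12L_m(L_m+K_Y),$$
$$\De_m:=2\De(Y)+2K_YL_m.$$
If $\gamma$ is small in terms of $c_1$, then $2\chi_q+\De_q=O(q^2+e^2)$ is less than $2\chi$. Let $m>q$ be the least integer such that
$$z:=2\chi_m+\De_m-2\chi-\De\ge0.$$
By minimality $(m-1+e)^2\le L_{m-1}^2<3\chi$, and so $z=O(\sqrt\chi)$ with a constant independent of $c_1$. Let $k\ge2$ be the least integer such that $s:=(k-1)(k-2)-z\ge0$. Then $k=O(\chi^{1/4})$ and $s\le2k$. Put
$$t:=\lceil\sqrt\De\rceil,\qquad w:=7t+2k+1=O(\sqrt\De),$$
and fix $c_1$ so that $e\ge2w+3$.

We claim that $\De-\De_m\ge8k$ if $c$ is large. In case (a) this holds because $\De_m=O(q\sqrt\chi)$. In case (b) we have $L_m^2\le2\chi+O(\De)$ and
$$(K_YL_m)^2-v_qL_m^2=e^2\big((K_YH)^2-v_qH^2\big)=O(\De).$$
So $\De_m\le\sqrt{8v_q\chi}+O(\De/\sqrt\chi)$. A large $c$ forces $\chi$ to be large, and we get $\De-\De_m\ge\frac c2\chi^{1/4}-O(1)$. The claim follows.

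Since $s\equiv\De-\De_m \pmod 2$, there is an integer $r\ge0$ satisfying the first of the following equalities. The second then follows from the definitions of $z$ and $s$:
\begin{equation}\label{target}
\De=\De_m+2r+3s+2(k-1),\qquad\chi=\chi_m-r-s-\tbinom k2.
\end{equation}
Note that $r+s\le t^2$. Apply Step 2 with $f$ and $g$ each having $t$ roots of multiplicity $7$ and one of multiplicity $2k+1$. We find a curve in $|2L_m|$ whose singularities are $r$ ordinary quadruple points, $s$ points with $6$-jet $x^3+y^6$ and one ordinary point of multiplicity $2k$.

Let $X$ be the double cover defined by $L_m$ and this curve. Passing to the minimal resolution $S$, the three kinds of points lower $(\chi,K^2)$ by $(1,2)$, $(1,1)$ and $(\binom k2,2(k-1)^2)$ respectively (cf.\ \cite{persson}). By \eqref{target}, $S$ has the required invariants. The divisor $K_X$ is the pull-back of $K_Y+L_m$, and $h^1(\OO_X)=q$ since $L_m$ is ample. The adjoint ideals of the three kinds of points are $\mathfrak m$, $\mathfrak m$ and $\mathfrak m^{k-1}$, and by Step 2 they impose independent conditions on $|K_Y+L_m|$. So $S\in\Sc_q$ by Step 3.

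\step{5}{Let $\gamma$ be the constant of case {\rm(a)}. There is an absolute constant $c$ such that the pair is realized in $\Sc_q$ if $\De\ge\gamma\chi$ and $T:=8\chi-K^2\ge c\,(q^2+\sqrt\chi)$.}
Let $Y'$ be the blow-up of $Y_0$ at the eight points lying over the centres of the pencils of vertical and horizontal lines. These pencils give free pencils $|F|$ and $|G|$ on $Y'$, with
$$F^2=G^2=0,\qquad FG=FH=GH=4,\qquad K_{Y'}F=K_{Y'}G=4q-2.$$
The divisor $K_{Y'}+F+G$ is the pull-back of $K_{Y_0}+2H$, hence nef.

Let $a,e>0$ and $d>b\ge0$. Let $D_1$ consist of $2a$ members of $|F|$ and $2b$ members of $|G|$, let $D_2$ consist of $2(d-b)$ other members of $|G|$, and let $D_3\in|2eH|$. Consider the $\Z_2^2$-cover $X\to Y'$ with these branch divisors and with
$$L_1=(d-b)G+eH,\qquad L_2=aF+bG+eH,\qquad L_3=aF+dG.$$
The $L_i$ are nef and big, so $h^1(\OO_X)=q$. By the formulae for such covers (\cite{cat}), $K_X$ is nef and
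\begin{align*}
K_X^2&=4(K_{Y'}+aF+dG+eH)^2,\\
T_X&:=8\chi(\OO_X)-K_X^2=4(q+7)+32ab+16e^2.
\end{align*}

Choose $a:=\lceil\sqrt\chi\rceil$, $t:=\lceil12\sqrt a\rceil$ and $e:=q+8t+2$. Since $T\le4\chi$, by taking $c$ large we may assume that $e\le\eta a$, for any given small $\eta>0$, and that $T\ge4(q+7)+16e^2$. Choose $b\ge0$ with $0\le T_X-T<32a$; then $b\le a$.

For $d=b+t$ we have $K_X^2\le T+O(\eta a^2)$. If $\eta$ is small this is less than $K^2=T+2\De$. Raising $d$ by one leaves $T_X$ unchanged and raises $K_X^2$ by $8(4q-2+4a+4e)\le96a$. So we can choose $d>b+t$ with $32a\le K_X^2-K^2\le128a$. Then the integers
$$s:=\chi(\OO_X)-\chi=\tfrac18(K_X^2-K^2+T_X-T),\qquad r:=K_X^2-K^2-s$$
lie between $0$ and $t^2$.

Take a grid of $2t$ vertical and $2t$ horizontal lines. Include the pull-backs of the vertical lines in $D_1$ and those of $t$ of the horizontal lines in $D_2$, and take the remaining components of $D_1$ and $D_2$ general. By Step 2, applied with roots of multiplicity $4$ and $w=8t$, we can choose $D_3$ so that:
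\begin{itemize}
\item at $r$ points of $D_1\cap D_2$ it is smooth and transversal to both;
\item at $s$ points of $D_1\setminus D_2$ it has an ordinary triple point, with no branch tangent to $D_1$;
\item elsewhere $D_3$ is smooth and $D_1+D_2+D_3$ has normal crossings.
\end{itemize}
Apart from nodes, $X$ then has $r$ points of type $\frac14(1,1)$ and $s$ simple elliptic points of degree $1$. Their minimal resolutions lower $(\chi,K^2)$ by $(0,1)$ and $(1,1)$ respectively (\cite{cat}). So the minimal resolution $S$ of $X$ has the required invariants.

At the elliptic points $\om_X$ is generated by the eigensheaf $\OO(K_{Y'}+L_2)$. These points impose independent conditions on $|K_{Y_0}+eH|$, by Step 2 with $w=2t$, and hence also on $|K_{Y'}+L_2|$. Thus $S\in\Sc_q$ by Step 3.

\medskip
Step 4\,(a) and Step 5 prove Theorem \ref{geo}\,(2). Now fix $q$ and take $c_q$ large. A pair as in Theorem \ref{boundary}\,(2) has $4\sqrt\chi\ge c_q$, so $\chi$ is large in terms of $q$. Such a pair is covered by Theorem \ref{geo}\,(2) if $\De\ge c\,q\sqrt\chi$, and by Step 4\,(b) otherwise.
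\end{proof}

\end{document}
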